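\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\A}{\mathcal A}
\newcommand{\vac}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Res}{Res}

\title[Associated varieties and finite conformal embeddings]{Associated varieties and finite conformal embeddings of vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a lying-over theorem for vertex algebras. If a strongly finitely generated vertex algebra $V$ is $C_1$--cofinite as a module for a subalgebra $U$, and $U$ is a direct summand of this module, then $U$ is strongly finitely generated and the morphism of associated varieties $X_V\to X_U$ is finite and surjective. This proves the conjecture of Arakawa, van Ekeren and Moreau on finite extensions whenever the irreducible summands are $C_1$--cofinite. In particular, it holds for all finite extensions of affine vertex operator algebras, at arbitrary levels. We also obtain necessary and sufficient conditions for $C_2$--cofiniteness of conformal subalgebras and for finiteness of decompositions.
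\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a vertex operator algebra conformally embedded into a vertex operator algebra $V$. One calls $V$ a \emph{finite extension} of $U$ if it decomposes into finitely many irreducible $U$--modules. Adamovi\'c and Per\v se \cite{AP} found such extensions among affine vertex operator algebras at negative integer levels, for instance $L_{G_2}(-2,0)<L_{D_4}(-2,0)$ and $L_{F_4}(-3,0)<L_{E_6}(-3,0)$. Many other examples are now known, both for affine algebras and for $W$--algebras (cf. \cite{AKMPP}, \cite{AvEM}). Often $V$ is understood much better than $U$, and the basic problem is to decide which finiteness properties $U$ inherits.

These properties are encoded in the associated variety $X_V$, the maximal spectrum of $R_V=V/C_2(V)$ (cf. \cite{A1}). A strongly finitely generated $V$ is $C_2$--cofinite exactly when $X_V$ is a point, and it is called quasi-lisse if $X_V$ has finitely many symplectic leaves \cite{AK}. An embedding $U<V$ induces a Poisson morphism
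$$\mu:X_V\longrightarrow X_U .$$
The homomorphism $R_U\to R_V$ is in general not injective. Arakawa, van Ekeren and Moreau \cite{AvEM} conjectured that \emph{$\mu$ is dominant for every finite extension}. Their evidence came from admissible levels. For the embeddings of $L_{G_2}(-2,0)$ and $L_{B_3}(-2,0)$ from \cite{AP} the conjecture was checked in \cite{ADFLM}, by means of explicit singular vectors. Fixed point subalgebras of finite groups were studied by Miyamoto \cite{M1}, \cite{M2} in the $C_2$--cofinite case, and their strong generation and associated varieties are treated in the recent paper of Riesen \cite{R}. See also \cite{GS} for a relative $C_1$ condition on permutation orbifolds, and \cite{V} for associated varieties of modules.

In this paper we study the problem without any group action, and with no assumption of simplicity or rigidity. We say that $V$ is \emph{$C_1$--cofinite over $U$} if the vectors $a_{-1}v$, where $a\in U$ has positive weight and $v\in V$, span a subspace of finite codimension. This is the analogue of a module-finite extension of rings. Our main result is the following.

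\begin{thm}\label{main}
Assume that $V$ is $C_1$--cofinite over a vertex subalgebra $U$, and that $U$ is a direct summand of the graded $U$--module $V$. Then $U$ is strongly finitely generated if and only if $V$ is. In that case:
\begin{enumerate}
\item the morphism $\mu:X_V\to X_U$ is finite and surjective;
\item $U$ is $C_2$--cofinite if and only if $V$ is $C_2$--cofinite;
\item $U$ is quasi-lisse if and only if $V$ is quasi-lisse.
\end{enumerate}
\end{thm}

In a finite extension $U$ is always a direct summand, and if $U$ is affine then the $C_1$ condition is automatic as well. So we obtain:

\begin{thm}\label{affine}
Let $U$ be a vertex operator algebra of affine type, of any level, conformally embedded into a vertex operator algebra $V$.
\begin{enumerate}
\item If $V$ is a finite extension of $U$, then $\mu$ is finite and surjective.
\item Assume that $V$ is quasi-lisse and that $U$ is a direct summand of $V$. Then $V$ has finite length as a $U$--module if and only if $U$ is quasi-lisse.
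\end{enumerate}
\end{thm}

We also show that a conformal subalgebra $U$ which is a direct summand of a $C_2$--cofinite vertex operator algebra $V$ of CFT type is $C_2$--cofinite \emph{if and only if} $V$ is $C_1$--cofinite over $U$ (Theorem \ref{lisse}). We do not prove the conjecture of \cite{AvEM} for finite extensions having an irreducible summand which is not $C_1$--cofinite.

Let us describe the method. For commutative vertex algebras, part (1) of Theorem \ref{main} comes down to the fact that a derivation of a finite-dimensional commutative algebra takes values in the radical. Singer and Wermer \cite{SW} derived this fact, for Banach algebras, from Liouville's theorem. In general there is no such algebra, but a point of $X_U$ still gives correlation functions on $V$. As in the work of Nahm \cite{N} and Huang \cite{H}, the $C_1$ condition yields differential equations for them. These equations may be irregular at infinity, so Liouville's theorem does not apply. We therefore place a large number of vertex operators on a square lattice, and use the classical principle that an entire function of order less than two is determined by its values on a lattice, by interpolation with the Weierstrass $\sigma$--function (cf. \cite{W}). The main technical point is an estimate for correlation functions which is uniform in the number of points (Lemma \ref{many}).

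We refer to \cite{FB} and \cite{FHL} for the basic theory of vertex algebras.

\section{A general result on associated varieties}\label{general}

All vertex algebras in this paper are of the form $V=\bigoplus_{w\in\frac12\Z_{\ge0}}V_w$, with $V_0=\C\vac$ and $\dim V_w<\infty$. Subalgebras are graded, and modules are graded by $\frac12\Z_{\ge0}$. We write $Y(v,z)=\sum_j v_jz^{-j-1}$, so that $v_j$ changes the weight by $\wt v-j-1$, and we set $Dv=v_{-2}\vac$. A Virasoro vector is needed only in Section \ref{applications}. Recall the formulas
\begin{align}
[a_j,b_l]&=\sum_{i\ge0}\binom ji(a_ib)_{j+l-i},\label{comm}\\
(a_{-1}b)_j&=\sum_{i\ge0}\big(a_{-i-1}b_{j+i}+b_{j-i-1}a_i\big).\label{iter}
\end{align}

For a $U$--module $M$ let
\begin{align*}
C_1^U(M)&=\spn\{a_{-1}m\mid a\in U_w,\ w>0,\ m\in M\},\\
C_2^U(M)&=\spn\{a_{-2}m\mid a\in U,\ m\in M\},\qquad \ov M=M/C_2^U(M).
\end{align*}
The space $C_2^U(M)$ contains $a_jm$ for all $j\le-2$. The Poisson algebra $R_U=\ov U$ acts on $\ov M$ by $\ov a\cdot\ov m=\ov{a_{-1}m}$. It is finitely generated if and only if $U$ is strongly finitely generated (cf. \cite{L}). We regard a point $\chi\in X_U$ as a character of $R_U$, and write $\chi(a)$ for $\chi(\ov a)$.

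\begin{de}
We say that $M$ is $C_1$--cofinite over $U$ if $\dim M/C_1^U(M)<\infty$.
\end{de}

For such a module we fix a finite set $Q_M$ of homogeneous vectors which spans a complement of $C_1^U(M)$. If $M$ is a vertex algebra containing $U$, we take $\vac\in Q_M$. By induction on the weight, $M$ is spanned by the vectors
\begin{equation}\label{span}
c^1_{-1}\cdots c^r_{-1}q\qquad(r\ge0,\ c^i\in U \text{ homogeneous},\ q\in Q_M).
\end{equation}
So $\ov M$ is a finitely generated $R_U$--module. Denote its support by $X_U(M)\subset X_U$.

\begin{thm}\label{support}
Assume that $U$ is strongly finitely generated and that $V\supset U$ is $C_1$--cofinite over $U$. Then $V$ is strongly finitely generated, $\mu$ is finite, and
$$\mu(X_V(M))=X_U(M)$$
for every $V$--module $M$ which is $C_1$--cofinite over $U$.
\end{thm}

\begin{proof}
The algebra $R_V$ is a quotient of the finitely generated $R_U$--module $\ov V$. This gives the first two assertions. It also shows that $\mu(X_V(M))$ is the support of $M/C_2^V(M)$ as an $R_U$--module. This module is a quotient of $\ov M$, so $\mu(X_V(M))\subset X_U(M)$. Its annihilator is a homogeneous ideal of $R_U$, which vanishes on $X_U(M)$ by Proposition \ref{key} below. This gives the opposite inclusion.
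\end{proof}

\begin{prop}\label{key}
Let $U,V,M$ be as in Theorem \ref{support}, and let $a\in U$ be a homogeneous vector such that $a_{-1}M\subset C_2^V(M)$. Then $\chi(a)=0$ for every $\chi\in X_U(M)$.
\end{prop}

The proof occupies Sections \ref{correlation}--\ref{proof}. We first look at two examples in which the $C_1$ condition fails.

\begin{example}
Let $\g$ be simply laced and let $U$ be the Heisenberg subalgebra of $V=L_{\g}(1,0)$ generated by a Cartan subalgebra $\mathfrak h$. The embedding is conformal and $U$ is a direct summand. But $X_V$ is a point, while $X_U=\mathfrak h^*$.
\end{example}

\begin{example}
Let $V=\C[x,y,g_2]$ be the commutative vertex algebra with generators of weights $2,3,4$ and $Dx=y$, $Dy=6x^2-g_2/2$, $Dg_2=0$. Set $g_3=4x^3-g_2x-y^2$ and $U=\C[g_2,g_3]$. Then $Dg_3=0$ and $V=U\oplus\bigoplus_{k\ge0}U\,D^kx$. So $V$ is generated by two vectors under the action of $U$ and $D$. But $X_V=\C$ and $X_U=\C^2$. Hence finite generation in this weaker sense is not enough in Theorem \ref{main}.
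\end{example}

\section{Correlation functions}\label{correlation}

In this section we assume only that $V\supset U$ and the $V$--module $M$ are $C_1$--cofinite over $U$.

A \emph{configuration} is a family $z=(z_n,\dots,z_1,z_0)$ of distinct complex numbers with $z_0=0$. For $\tau=v^n\otimes\cdots\otimes v^1\otimes m\in V^{\otimes n}\otimes M$, let $Y_w(\tau;z)$ be the component of weight $w$ of
$$Y(v^n,z_n)\cdots Y(v^1,z_1)m .$$
It is a rational function with values in $M_w$, regular on the set of configurations, and it does not depend on the order of the vertex operators. A superscript $(i)$ indicates that an operator acts on the $i$-th tensor factor, the factor $M$ having index $0$. We have $\partial_{z_i}Y_w(\tau;z)=Y_w(D^{(i)}\tau;z)$ for $i\ne0$. For homogeneous $\tau$ the function $Y_w(\tau;z)$ is homogeneous of degree $w-\wt\tau$, so
\begin{equation}\label{euler}
(w-\wt\tau)Y_w(\tau;z)=\sum_{i\ne0}z_i\,Y_w(D^{(i)}\tau;z).
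\end{equation}
For $v\in V$, the Laurent expansion at $x=z_i$ is
\begin{equation}\label{ope}
Y_w(v\otimes\tau;x,z)=\sum_{k\in\Z}Y_w(v^{(i)}_{-k-1}\tau;z)(x-z_i)^k .
\end{equation}
These are the usual rationality, commutativity and associativity properties (cf. \cite{FB}, \cite{FHL}).

Let $\ov Y_w$ be the image of $Y_w$ in $\ov M$. We call $\beta\in V^{\otimes n}\otimes M$ \emph{basic} if it is a tensor product of $n$ elements of $Q_V$ and an element of $Q_M$.

\begin{lem}\label{reduction}
For homogeneous $c\in U$ and $k\ge0$ we have
\begin{multline}\label{ward0}
\ov Y_w(c^{(i)}_{-k-1}\tau;z)=\delta_{k,0}\,\ov c\cdot\ov Y_{w-\wt c}(\tau;z)\\
+\sum_{l\ne i}\sum_{j\ge0}\binom{-j-1}{k}\frac{\ov Y_w(c^{(l)}_j\tau;z)}{(z_i-z_l)^{j+k+1}} .
\end{multline}
Moreover, for homogeneous $\tau$ there are finitely many basic tensors $\beta_s$, homogeneous vectors $b^s\in U$ with $\wt b^s\le\wt\tau$, and polynomials $f_s$ in the $(z_i-z_l)^{-1}$, all independent of $w$, such that
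\begin{equation}\label{red}
\ov Y_w(\tau;z)=\sum_sf_s(z)\,\ov{b^s}\cdot\ov Y_{w-\wt b^s}(\beta_s;z).
\end{equation}
\end{lem}

\begin{proof}
The rational function $\ov Y_w(c\otimes\tau;x,z)$ tends to $\ov c\cdot\ov Y_{w-\wt c}(\tau;z)$ as $x\to\infty$, since $c_jM\subset C_2^U(M)$ for $j\le-2$. So it is the sum of this limit and of its principal parts, which are given by (\ref{ope}). Taking the coefficient of $(x-z_i)^k$ we get (\ref{ward0}). A homogeneous tensor is a linear combination of basic tensors and of tensors $c^{(i)}_{-1}\tau'$ with $\wt c>0$. Hence (\ref{red}) follows from (\ref{ward0}) by induction on $\wt\tau$.
\end{proof}

Let now $\chi\in X_U(M)$. By Nakayama's lemma there is a nonzero linear form $\phi$ on $\ov M$ such that $\phi(\ov c\cdot\ov m)=\chi(c)\phi(\ov m)$. Define
$$F(\tau;z)=\sum_w\phi\big(\ov Y_w(\tau;z)\big),\qquad \nu(z)=\max_{\beta\ \mathrm{basic}}|F(\beta;z)| .$$

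\begin{lem}\label{conv}
The series $F(\tau;z)$ converges locally uniformly on the set of configurations, and $\nu(z)>0$. For $c\in U$ and $k\ge0$ we have
\begin{equation}\label{ward}
F(c^{(i)}_{-k-1}\tau;z)=\delta_{k,0}\chi(c)F(\tau;z)+\sum_{l\ne i}\sum_{j\ge0}\binom{-j-1}{k}\frac{F(c^{(l)}_j\tau;z)}{(z_i-z_l)^{j+k+1}} .
\end{equation}
For $v\in V$, the function $F(v\otimes\tau;x,z)$ is holomorphic in $x$ outside the points $z_i$. Its derivative is $F(Dv\otimes\tau;x,z)$, and its Laurent series at $z_i$ is $\sum_kF(v^{(i)}_{-k-1}\tau;z)(x-z_i)^k$.
\end{lem}

\begin{proof}
Fix a compact set of configurations, and let $\xi_w$ be the maximum of $|\phi(\ov Y_w(\beta;z))|$ over this set and over all basic $\beta$. By (\ref{euler}) and (\ref{red}) there is a constant $C$ such that
$$(w-C)\,\xi_w\le C\max_{w-C\le w'\le w}\xi_{w'} .$$
For large $w$ this gives $\xi_w\le\frac12\max_{w-C\le w'<w}\xi_{w'}$, so $\xi_w$ decays geometrically. Thus the series converges for basic tensors, and by (\ref{red}) for all tensors. We have $F(\vac^{\otimes n}\otimes q;z)=\phi(\ov q)$, and this is nonzero for some $q\in Q_M$ by (\ref{span}). The other assertions follow by summing over $w$ and using Cauchy's formula.
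\end{proof}

\section{On correlation functions with many points}\label{estimates}

In this section and the next one we also assume that $U$ is strongly generated by a finite set $\A$ of homogeneous vectors of positive weight. Fix $0<\e<1$. For a parameter $\rho\ge1$ set
$$N=\rho^{1-\e},\qquad \gamma_k=\frac{1}{\rho^{k}(k+1)^{1+\e}}\quad(k\ge0).$$
Constants may depend on $\e$, but never on $\rho$. Note that $N^{1+\e}=o(\rho)$ and that
\begin{equation}\label{gamma}
\sum_{k\ge0}\rho^k\gamma_k\le C,\qquad \sum_{i=0}^k\gamma_i\gamma_{k-i}\le C\gamma_k,\qquad \gamma_{k+j}\le\rho^{-j}\gamma_k\quad(j\ge0).
\end{equation}

By (\ref{iter}) and induction, $C_1^U(M)$ is the sum of the spaces $a_{-k-1}M$ with $a\in\A$ and $k\ge0$. So $M$ is spanned by the \emph{monomials}
$$a^1_{-k_1-1}\cdots a^r_{-k_r-1}q\qquad(a^i\in\A,\ k_i\ge0,\ q\in Q_M).$$
The \emph{size} of this expression is $\gamma_{k_1}\cdots\gamma_{k_r}$. For $m\in M_w$ with $w\le N$, let $\|m\|$ be the infimum of $\sum_s|\alpha_s|\,\mathrm{size}(m_s)$ over all ways of writing $m=\sum_s\alpha_sm_s$ with monomials $m_s$ of weight $w$. For $w>N$ we put $\|m\|=0$. This defines a seminorm on each $M_w$, and
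$$\|a_{-k-1}m\|\le\gamma_k\|m\|\qquad(a\in\A,\ k\ge0).$$
For a fixed vector $m$, the number $\|m\|$ is bounded as a function of $\rho$. All of this applies in particular to $M=V$. In the rest of this section all vectors are homogeneous.

\begin{lem}\label{one}
There are constants $B$ and $C_c$ $(c\in U)$ such that, for all sufficiently large $\rho$,
\begin{align}
\sum_{j\ge0}\rho^{-j}\|a_jm\|&\le BN^{\e}(1+\wt m)\|m\| &&(a\in\A,\ \wt a+\wt m\le N),\label{pos}\\
\|c_{-k-1}m\|&\le C_c\,\gamma_k\|m\| &&(k\ge0,\ \wt c+\wt m\le N).\label{neg}
\end{align}
\end{lem}

\begin{proof}
For $w\le N$ consider the statement
$$H(w):\qquad \sum_{j\ge0}\rho^{-j-1}\|a_jm\|\le\|m\|\quad\text{whenever }a\in\A,\ \wt a+\wt m\le w .$$
We first find constants $C_c$, depending only on $c$ and $\e$, such that $H(w)$ implies both (\ref{neg}) and
\begin{equation}\label{all}
\sum_{j\in\Z}\rho^{-j-1}\|c_jm\|\le C_c\|m\|
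\end{equation}
whenever $\wt c+\wt m\le w$.

This is clear for $c=\vac$. By induction on $\wt c$ and linearity we may assume that $c=b_{-1}d$, where $b=D^la/l!$ with $a\in\A$, and where $C_d$ is already found. We have $b_{-k-1}=\binom{k+l}{l}a_{-k-l-1}$ and $b_j=(-1)^l\binom jl a_{j-l}$. Only $k+l\le N$ and $j\le N$ matter in the next line, and then both binomial coefficients are at most $\rho^l$. Hence
$$\|b_{-k-1}m'\|\le\gamma_k\|m'\|\quad\text{for all }m',\qquad \sum_{j\ge0}\rho^{-j-1}\|b_jm\|\le\|m\| .$$
The estimates for $d$ apply to $m$ and to $b_im$ $(i\ge0)$, since $\wt d+\wt(b_im)\le w$. So (\ref{iter}) gives
\begin{align*}
\sum_{j\in\Z}\rho^{-j-1}\|c_jm\|&\le C_d\sum_{i\ge0}\rho^i\gamma_i\|m\|+C_d\sum_{i\ge0}\rho^{-i-1}\|b_im\|,\\
\|c_{-k-1}m\|&\le C_d\sum_{i=0}^k\gamma_i\gamma_{k-i}\|m\|+\sum_{j\ge0}\gamma_{k+j+1}\big(\|d_jm\|+C_d\|b_jm\|\big).
\end{align*}
By (\ref{gamma}) we get the required constant $C_c$.

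Now choose $B$ such that $B\ge2\sum_{i\ge0}C_{a_ib}$ and $B\ge\sum_{j\ge0}\|a_jq\|$ for all $a,b\in\A$, $q\in Q_M$ and $\rho\ge1$. (Here $C_0=0$.) Take $\rho$ so large that $BN^\e(1+N)\le\rho$. We prove (\ref{pos}) by induction on $w=\wt a+\wt m$. By the choice of $\rho$, the induction hypothesis implies $H(w-1)$.

It suffices to treat a monomial $m$, with its size in place of $\|m\|$. The case $m\in Q_M$ holds by the choice of $B$. Let $m=b_{-k-1}m'$ with $b\in\A$. Then
$$a_jm=b_{-k-1}a_jm'+\sum_{i\ge0}\binom ji(a_ib)_{j-i-k-1}m' .$$
All terms vanish for $j>N$, and otherwise $\binom ji\le\rho^i$. We apply the induction hypothesis to the first term and (\ref{all}) to the others, and get
\begin{align*}
\sum_{j\ge0}\rho^{-j}\|a_jm\|&\le\Big(\gamma_kBN^\e(1+\wt m')+\tfrac12B\rho^{-k}\Big)\mathrm{size}(m')\\
&=B\Big(N^\e(1+\wt m')+\tfrac12(k+1)^{1+\e}\Big)\mathrm{size}(m).
\end{align*}
Since $k+1\le N$ and $\frac12(k+1)\le\wt m-\wt m'$, this proves (\ref{pos}). Therefore $H(N)$ holds, and (\ref{neg}) follows.
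\end{proof}

\begin{lem}\label{taylor}
There is a constant $C$ such that $\|p_jq\|\le C$ for all $p\in Q_V$, $q\in Q_M$, $j\in\Z$ and all sufficiently large $\rho$.
\end{lem}

\begin{proof}
Write $y_w(v,m)=Y_w(v\otimes m;1,0)$; this is the vector $v_jm$ of weight $w$, if there is one, and zero otherwise. Let $\xi_w$ be the maximum of $\|y_{w'}(p,q)\|$ over $w'\le w$, $p\in Q_V$ and $q\in Q_M$. For $c\in U$, formulas (\ref{iter}) and (\ref{comm}) give
\begin{align*}
y_w(c_{-1}v,m)&=\sum_{k\ge0}c_{-k-1}\,y_{w-\wt c-k}(v,m)+\sum_{j\ge0}y_w(v,c_jm),\\
y_w(v,c_{-1}m)&=c_{-1}\,y_{w-\wt c}(v,m)-\sum_{j\ge0}(-1)^jy_w(c_jv,m).
\end{align*}
By (\ref{neg}) and induction on $\wt v+\wt m$, there are constants $C_{v,m}$ such that $\|y_w(v,m)\|\le C_{v,m}\xi_w$ for all $w\le N$. By (\ref{euler}) we have
$$(w-\wt p-\wt q)\,y_w(p,q)=y_w(Dp,q).$$
So there is $w_0$, independent of $\rho$, such that $\|y_w(p,q)\|\le\frac12\xi_w$ for all $w>w_0$ and all $p,q$. Hence $\xi_w\le\xi_{w_0}$ for all $w$, and $\xi_{w_0}$ is bounded as a function of $\rho$.
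\end{proof}

Let $\chi$, $F$ and $\nu$ be as in Section \ref{correlation}.

\begin{lem}\label{many}
For all sufficiently large $\rho$ the following holds. Assume that $|\chi(a)|\le\frac12$ for $a\in\A$, and that the configuration $z$ has at most $N$ points, with mutual distances at least $3\rho$. Then
$$|F(\tau;z)|\le\nu(z)\prod_i\|\tau_i\|$$
for every $\tau=\tau_n\otimes\cdots\otimes\tau_0$ of weight at most $N$.
\end{lem}

\begin{proof}
We use induction on $\wt\tau$. It suffices to treat tensor products of monomials, with sizes in place of seminorms. For basic tensors there is nothing to prove. Otherwise $\tau=a^{(i)}_{-k-1}\tau'$, where $a\in\A$ and $\tau'$ is a tensor product of monomials. Let $s$ be the product of their sizes. Since $\sum_{j\ge0}\binom{j+k}{k}3^{-j-k-1}=2^{-k-1}$, we have
$$\Big|\binom{-j-1}{k}(z_i-z_l)^{-j-k-1}\Big|\le(2\rho)^{-k-1}\rho^{-j}.$$
So (\ref{ward}), the induction hypothesis and (\ref{pos}) give
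$$|F(\tau;z)|\le\nu(z)\,s\Big(\tfrac12\delta_{k,0}+(2\rho)^{-k-1}BN^\e\sum_l(1+\wt\tau'_l)\Big).$$
The sum over $l$ is at most $2N$, and $N^{1+\e}=o(\rho)$. For large $\rho$ the expression in parentheses is therefore at most $\gamma_k$, for all $k\ge0$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{proof}

Let $a$ be as in Proposition \ref{key}, and let $\chi\in X_U(M)$. Choose an integer $\Delta\ge1$ which bounds the weights of $a$ and of all elements of $Q_V$ and $Q_M$. We apply Section \ref{estimates} with $\e=\frac1{6(\Delta+1)}$ and large $\rho$. Set
$$t=\rho^{-3\e},\qquad L=\lfloor\rho^{\frac12-\e}\rfloor,\qquad S=12\rho ,$$
so that $t^{\Delta+1}=\rho^{-1/2}$. Since $\ov M$ is graded, the character $\chi_t(c)=t^{\wt c}\chi(c)$ also belongs to $X_U(M)$. From now on $F$ and $\nu$ are associated to $\chi_t$.

Let $\Lambda$ be the set of Gaussian integers whose real and imaginary parts lie in $[-L,L]$. We use the configuration $z$ consisting of the points $z_\lambda=S\lambda$ $(\lambda\in\Lambda)$, and the configurations $(x,z)$ for $x$ in
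$$\Omega=\{x\in\C:\ |x-z_\lambda|\ge S/4\ \text{ for all }\lambda\in\Lambda\}.$$
They have $O(\rho^{1-2\e})$ points, and all tensors to which we apply Lemma \ref{many} have weight $O(\rho^{1-2\e})=o(N)$. So the assumptions of that lemma hold for large $\rho$. Below, $C$ denotes various constants which do not depend on $\rho$, $x$, $\lambda$ or on the choice of basic tensors.

Let $\zeta$ be one of these configurations. At most $O(r^2)$ of its points lie within distance $rS$ $(r\ge1)$ from a given one, so
$$\sum_{l\ne i}|\zeta_i-\zeta_l|^{-1}\le CL/S\le Ct^{\Delta+1}.$$
Assume that the $i$-th factor of $\tau$ belongs to a fixed finite set of homogeneous vectors, and that all other factors belong to $Q_V$ or $Q_M$. For a fixed homogeneous $c\in U$, Lemma \ref{many} and (\ref{ward}) then give
\begin{equation}\label{approx}
\big|F(c^{(i)}_{-1}\tau;\zeta)-t^{\wt c}\chi(c)F(\tau;\zeta)\big|\le Ct^{\Delta+1}\nu(\zeta).
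\end{equation}

Let $\Gamma$ be the boundary of the square with vertices $(L+\frac12)(\pm1\pm\sqrt{-1})$.

\begin{lem}\label{growth}
We have $\nu(x,z)\le\exp(C\rho^{1-3\e}\log\rho)\,\nu(z)$ for $x\in S\,\Gamma$.
\end{lem}

\begin{proof}
For $p\in Q_V$ and a basic tensor $\beta$ put
$$f_{p,\beta}(x)=t^{-\wt p}F(p\otimes\beta;x,z),\qquad G(x)=\max_{p,\beta}|f_{p,\beta}(x)|\ge\nu(x,z).$$
By (\ref{span}), $Dp$ is a linear combination of vectors $c^1_{-1}\cdots c^r_{-1}p'$ with $p'\in Q_V$ and $\sum_i\wt c^i=\wt p+1-\wt p'$. Repeated use of (\ref{approx}) shows that
$$|F(Dp\otimes\beta;x,z)|\le C\big(t^{\wt p+1}+t^{\Delta+1}\big)G(x)\qquad(x\in\Omega).$$
Therefore $|f'_{p,\beta}(x)|\le CtG(x)$ on $\Omega$.

Fix $\lambda\in\Lambda$, and let $G_0$ be the maximum of $G$ on the circle $|x-z_\lambda|=S/4$. The annulus $S/4\le|x-z_\lambda|\le3S/4$ is contained in $\Omega$. Gronwall's inequality along its radii gives
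\begin{equation}\label{annulus}
G(x)\le3^{K}G_0\quad\text{on this annulus},
\end{equation}
where $K$ is a positive integer, independent of $\lambda$, with $K\le CtS=O(\rho^{1-3\e})$.

Consider the Laurent series of $f_{p,\beta}$ at $z_\lambda$. By (\ref{annulus}) and Cauchy's estimate on the outer circle, its term of degree $k$ is at most $3^{K-k}G_0$ on the inner circle. So the terms of degree $k>K$ contribute at most $G_0/2$ there. The other coefficients are
$$t^{-\wt p}F(p^{(\lambda)}_{-k-1}\beta;z)\qquad(-2\Delta\le k\le K).$$
By Lemmas \ref{taylor} and \ref{many} they are bounded by $Ct^{-\Delta}\nu(z)$. Hence
$$G_0\le\tfrac12G_0+Ct^{-\Delta}S^{K}\nu(z).$$
Every point of $S\,\Gamma$ is at distance between $S/2$ and $S/\sqrt2$ from some $z_\lambda$. The claim now follows from (\ref{annulus}).
\end{proof}

\begin{lem}\label{small}
Fix homogeneous vectors $v\in V$ and $m\in M$. Let $\tau$ be a tensor with factor $m$ at $z_0$ and with elements of $Q_V$ at the other points. Then
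$$|F(v^{(0)}_{-2}\tau;z)|\le C\rho^{-1}\nu(z).$$
\end{lem}

\begin{proof}
Let $\sigma$ be the Weierstrass $\sigma$--function of the lattice of Gaussian integers. It is entire, with simple zeros at the lattice points and no other zeros. Moreover $\sigma(y)=y+O(y^5)$, and $|\sigma(y)|\exp(-\pi|y|^2/2)$ is periodic with respect to the lattice. Put
$$\kappa(y)=\frac1{y\,\sigma(y)},\qquad \kappa_{\lambda,k}=\Res_{y=\lambda}\,(y-\lambda)^k\kappa(y).$$
Then $|\kappa(y)|\le C\exp(-\pi|y|^2/2)$ at distance at least $\frac14$ from the lattice. Integrating over circles of radius $\frac14$ we see that $\sum_\lambda|\kappa_{\lambda,k}|$, taken over the whole lattice, is finite for each $k$. For $k\ge1$ all $\kappa_{\lambda,k}$ vanish, except that $\kappa_{0,1}=1$. By Lemma \ref{conv} and the residue theorem,
\begin{multline*}
\frac1{2\pi\sqrt{-1}}\int_\Gamma F(v\otimes\tau;Sy,z)\,\kappa(y)\,dy\\
=S\,F(v^{(0)}_{-2}\tau;z)+\sum_{k\le0}\sum_{\lambda\in\Lambda}S^k\kappa_{\lambda,k}\,F(v^{(\lambda)}_{-k-1}\tau;z).
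\end{multline*}
In the double sum $k$ runs through a fixed finite set, and by Lemma \ref{many} the sum is bounded by $C\nu(z)$. By Lemmas \ref{many} and \ref{growth} the integral is bounded by
$$CL\exp\big(C\rho^{1-3\e}\log\rho-\pi L^2/2\big)\,\nu(z).$$
Since $L^2\sim\rho^{1-2\e}$, this is at most $\nu(z)$ for large $\rho$. It remains to divide by $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For each $q\in Q_M$ write $a_{-1}q$ as a finite sum of vectors $v_{-2}m$, with homogeneous $v\in V$ and $m\in M$. These expressions do not depend on $\rho$. Choose a basic tensor $\beta$ with $|F(\beta;z)|=\nu(z)$. Lemma \ref{small} gives $|F(a^{(0)}_{-1}\beta;z)|\le C\rho^{-1}\nu(z)$. Together with (\ref{approx}) we get
$$t^{\wt a}|\chi(a)|\,\nu(z)\le Ct^{\Delta+1}\nu(z).$$
Since $\nu(z)>0$ and $\wt a\le\Delta$, this means that $|\chi(a)|\le Ct$. Letting $\rho\to\infty$ we obtain $\chi(a)=0$.
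\end{proof}

\section{On finiteness properties of the subalgebra}

In this section we deduce Theorem \ref{main} from Theorem \ref{support}.

\begin{proof}[Proof of Theorem \ref{main}]
If $U$ is strongly finitely generated, then so is $V$ by Theorem \ref{support}. The converse is Lemma \ref{AT} below. Since $U$ is a direct summand of $V$, the $R_U$--module $R_U$ is a direct summand of $\ov V$. Hence $X_U(V)=X_U$, and Theorem \ref{support} for $M=V$ gives (1). In particular $\dim X_U=\dim X_V$, which proves (2). Assertion (3) follows from (1) and Lemma \ref{leaves}.
\end{proof}

The next result is an analogue of the Artin--Tate lemma. We use the following facts due to Li \cite{L}. There is a decreasing filtration $V=E_0\supset E_1\supset\cdots$ with $E_1=C_2^V(V)$. The product $u_{-1}v$ makes $\bigoplus_iE_i/E_{i+1}$ a graded commutative algebra. The operator $D$ induces a derivation of degree one, and $R_V$ generates this differential algebra. Finally, for every $n\ge2$ the space $C_n(V)=\spn\{u_{-n}v\mid u,v\in V\}$ contains $E_i$ for large $i$.

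\begin{lem}\label{AT}
Under the assumptions of Theorem \ref{main}, if $V$ is strongly finitely generated then so is $U$.
\end{lem}

\begin{proof}
The algebra $R_V$ is Noetherian, and it is a finitely generated $R_U$--module. So there is an ideal $J\subset R_U$, generated by finitely many homogeneous elements of positive weight, such that $\dim R_V/JR_V<\infty$.

We apply Lemma \ref{reduction} with $M=V$ and $z=(1,0)$. Enlarge $J$ by the finitely many elements $\ov{b^s}$ of positive weight which occur in (\ref{red}) for the tensors $D^{(1)}\beta$ with $\beta$ basic. By (\ref{euler}),
$$(w-\wt\beta)\,\ov Y_w(\beta;z)\equiv\sum_{\beta'}\alpha_{\beta,\beta'}\ov Y_w(\beta';z)\pmod{J\ov V}$$
with scalars $\alpha_{\beta,\beta'}$ independent of $w$. So there is a positive integer $w_0$ such that $\ov Y_w(\beta;z)\in J\ov V$ for all $w\ge w_0$ and all basic $\beta$. By (\ref{red}) we get $\ov Y_w(\tau;z)\in J\ov V$ whenever $w\ge w_0+\wt\tau$. This says that $C_{w_0+1}(V)$ maps to zero in $\ov V/J\ov V$, and hence so does $E_i$ for large $i$.

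Each $E_i/E_{i+1}$ is a finitely generated $R_V$--module, so it is finite-dimensional modulo $J$. It follows that $\dim\ov V/J\ov V<\infty$. The direct summand $R_U/J$ is then finite-dimensional too. Thus the ideal of $R_U$ spanned by the elements of positive weight is finitely generated, and $R_U$ is a finitely generated algebra.
\end{proof}

\begin{lem}\label{leaves}
Let $\mu:X\to Z$ be a finite surjective Poisson morphism of affine Poisson varieties. Then $X$ has finitely many symplectic leaves if and only if $Z$ does.
\end{lem}

\begin{proof}
Irreducible components, singular loci and degeneracy loci are Poisson subvarieties. So a Poisson variety has finitely many leaves if and only if all its irreducible closed Poisson subvarieties are generically symplectic, and then the leaves are locally closed (cf. \cite{BG}).

Assume that $Z$ has this property, and let $X'\subset X$ be an irreducible closed Poisson subvariety. Then $\mu(X')$ is a Poisson subvariety and $X'\to\mu(X')$ is generically \'etale. Hence $X'$ is generically symplectic.

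Conversely, assume that $X$ has finitely many leaves. Let $Z'\subset Z$ be an irreducible closed Poisson subvariety, and let $X'$ be a component of $\mu^{-1}(Z')$ which maps onto $Z'$. The Hamiltonian vector fields of the functions $f\circ\mu$, $f\in\C[Z]$, preserve the ideal of $\mu^{-1}(Z')$, so they are tangent to $X'$. Near a general point $x$, the variety $X'$ lies in one leaf $\mathcal L$ and is \'etale over $Z'$. The differentials of the functions $f\circ\mu$ span a subspace of $T_x^*\mathcal L$ of dimension at least $\dim X'$. Since $\mathcal L$ is symplectic, their Hamiltonian vectors span $T_xX'$. Therefore Hamiltonian vectors span $T_{\mu(x)}Z'$, and $Z'$ is generically symplectic.
\end{proof}

\section{Some conformal embeddings}\label{applications}

We now assume that $U$ and $V$ have a common Virasoro vector. Then all $U$--submodules of $V$ are graded. We say that $U$ is of affine type if it is generated by $U_1$.

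\begin{lem}\label{length}
If $U$ has integer weights and is quasi-lisse, then $V$ has finite length as a $U$--module.
\end{lem}

\begin{proof}
By \cite{AK}, a quasi-lisse vertex operator algebra has finitely many irreducible ordinary modules. Every nonzero subquotient of $V$ has one of them as a subquotient. So there is $h$ such that every nonzero subquotient of $V$ contains a nonzero vector of weight at most $h$. The length of $V$ is then at most $\sum_{w\le h}\dim V_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
Assume that $V$ has finite length over $U$. Then it is generated by $T=\bigoplus_{w\le h}V_w$ for some $h$. The space $T$ is stable under the operators $x_j$ with $x\in U_1$ and $j\ge0$. By the Poincar\'e--Birkhoff--Witt theorem, $V=T+C_1^U(V)$. So $V$ is $C_1$--cofinite over $U$. Also, $U$ is strongly generated by a basis of $U_1$.

A finite extension is a semisimple $U$--module, so $U$ is a direct summand of it. Now (1) and the ``only if'' part of (2) follow from Theorem \ref{main}. The ``if'' part is Lemma \ref{length}.
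\end{proof}

\begin{thm}\label{lisse}
Let $V$ be a $C_2$--cofinite vertex operator algebra of CFT type, and let $U$ be a conformal subalgebra which is a direct summand of $V$. Then $U$ is $C_2$--cofinite if and only if $V$ is $C_1$--cofinite over $U$.
\end{thm}

\begin{proof}
Sufficiency follows from Theorem \ref{main}. If $U$ is $C_2$--cofinite, then $V$ has finite length by Lemma \ref{length}. Irreducible $U$--modules are $C_2$--cofinite by \cite{B}, so $\dim V/C_1^U(V)\le\dim\ov V<\infty$.
\end{proof}

The assumption that $U$ is a direct summand holds whenever $V$ is self-dual and $U$ is simple. Indeed, the invariant bilinear form of $V$ is then non-degenerate on $U$, and $V=U\oplus U^\perp$.

\begin{example}
Let $k$ be an admissible level for $\g$ and let $f\in X_{L_{\g}(k,0)}$. The associated variety of the simple $W$--algebra $W_k(\g,f)$ is a Poisson subvariety of a nilpotent Slodowy slice \cite{A2}, so $W_k(\g,f)$ is quasi-lisse. Assume that its affine subalgebra $U$ is conformal and is a direct summand. By Theorem \ref{affine}, $W_k(\g,f)$ has finite length over $U$ if and only if $U$ is quasi-lisse. The levels of $U$ need not be admissible.
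\end{example}

\begin{example}
Consider the following finite extensions from \cite{AP}.
$$
\begin{array}{|c|c|c|c|}
\hline
U & V & \dim X_V & \text{dense orbit in }X_U\\ \hline
L_{G_2}(-2,0) & L_{D_4}(-2,0) & 10 & G_2(a_1)\\ \hline
L_{B_3}(-2,0) & L_{D_4}(-2,0) & 10 & (3,1^4)\\ \hline
L_{F_4}(-3,0) & L_{E_6}(-3,0) & 22 & \widetilde A_1\\ \hline
\end{array}
$$
In each case $X_V$ is the closure of the minimal nilpotent orbit \cite{AM}. By Theorem \ref{affine}, $X_U$ is irreducible of the same dimension and has finitely many leaves. So it is the closure of the unique nilpotent orbit of that dimension, which is given in the last column. No singular vectors of the smaller algebra are needed. We include these cases only as an illustration. The first two are discussed in \cite{ADFLM}, and all three are fixed point subalgebras of finite groups (cf. \cite{R}; see also \cite{ADS}).
\end{example}

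\begin{thebibliography}{AKMPP}

\bibitem[ADS]{ADS} D. Adamovi\'c, X. Dai, K. Sun, Classification of quasi-lisse simple affine vertex algebras, arXiv:2611.12723.

\bibitem[AKMPP]{AKMPP} D. Adamovi\'c, V. G. Kac, P. M\"oseneder Frajria, P. Papi, O. Per\v se, Finite vs infinite decompositions in conformal embeddings, Comm. Math. Phys. 348 (2016), 445--473.

\bibitem[AP]{AP} D. Adamovi\'c, O. Per\v se, Some general results on conformal embeddings of affine vertex operator algebras, arXiv:1101.4484.

\bibitem[A1]{A1} T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, Math. Z. 270 (2012), 559--575.

\bibitem[A2]{A2} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, Int. Math. Res. Not. (2015), 11605--11666.

\bibitem[ADFLM]{ADFLM} T. Arakawa, X. Dai, J. Fasquel, B. Li, A. Moreau, On some simple orbifold affine VOAs at non-admissible level arising from rank one 4D SCFTs, arXiv:2403.04472.

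\bibitem[AvEM]{AvEM} T. Arakawa, J. van Ekeren, A. Moreau, Singularities of nilpotent Slodowy slices and collapsing levels of $W$-algebras, arXiv:2102.13462.

\bibitem[AK]{AK} T. Arakawa, K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, arXiv:1610.05865.

\bibitem[AM]{AM} T. Arakawa, A. Moreau, Joseph ideals and lisse minimal $W$-algebras, J. Inst. Math. Jussieu 17 (2018), 397--417.

\bibitem[BG]{BG} K. A. Brown, I. Gordon, Poisson orders, symplectic reflection algebras and representation theory, J. Reine Angew. Math. 559 (2003), 193--216.

\bibitem[B]{B} G. Buhl, A spanning set for VOA modules, J. Algebra 254 (2002), 125--151.

\bibitem[FB]{FB} E. Frenkel, D. Ben-Zvi, Vertex algebras and algebraic curves, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang, J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, Mem. Amer. Math. Soc. 104 (1993).

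\bibitem[GS]{GS} Y. Gu, J. Sun, $C_2$-cofiniteness of permutation orbifolds I: relative $C_1$ descent, arXiv:2611.06201.

\bibitem[H]{H} Y.-Z. Huang, Differential equations and intertwining operators, Commun. Contemp. Math. 7 (2005), 375--400.

\bibitem[L]{L} H. Li, Abelianizing vertex algebras, Comm. Math. Phys. 259 (2005), 391--411.

\bibitem[M1]{M1} M. Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, Comm. Math. Phys. 335 (2015), 1279--1286.

\bibitem[M2]{M2} M. Miyamoto, $C_2$-cofiniteness of orbifold models for finite groups, arXiv:1812.00570.

\bibitem[N]{N} W. Nahm, Quasi-rational fusion products, Internat. J. Modern Phys. B 8 (1994), 3693--3702.

\bibitem[R]{R} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

\bibitem[SW]{SW} I. M. Singer, J. Wermer, Derivations on commutative normed algebras, Math. Ann. 129 (1955), 260--264.

\bibitem[V]{V} J. Villarreal, Associated varieties of ordinary modules over quasi-lisse vertex algebras, arXiv:2511.02209.

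\bibitem[W]{W} J. M. Whittaker, Interpolatory function theory, Cambridge Univ. Press, 1935.

\end{thebibliography}

\end{document}
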